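\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}

\begin{document}
\title[A two-point proof of $C^{1,\alpha}$-regularity]{A two-point proof of $C^{1,\alpha}$-regularity for degenerate/singular fully nonlinear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the interior $C^{1,\alpha}$-estimate of Lee, Lee, and Yun for
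$$u_t=|Du|^{\gamma}F(D^2u)+f,\qquad \gamma>-1.$$
It rests on a Hopf-type lemma for the differences $u(x,t)-u(y,t)$, and the only result it quotes is the theorem on sums. The operator $F$ need not be convex or differentiable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The subject of this paper is the H\"older continuity of the gradient of viscosity solutions of
\begin{equation}\label{eq:main}
	u_t=|Du|^{\gamma}F(D^2u)+f,
\end{equation}
where $\gamma>-1$ and $F$ is uniformly elliptic. Lee, Lee, and Yun \cite[Theorem 1.1]{LLY24} obtained the following estimate for convex $F\in C^{1,1}$ (in the journal version, for convex or concave $F\in C^{1,\kappa}$). We prove it by a direct argument that needs only the ellipticity condition \ref{F1} of Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
	Let $\gamma>-1$, let $F$ satisfy \ref{F1}, and let $f\in C(Q_1)\cap L^\infty(Q_1)$. There is $\alpha\in(0,1)$, depending only on $n$, $\lambda$, $\Lambda$, and $\gamma$, such that every bounded viscosity solution $u$ of \eqref{eq:main} in $Q_1$ belongs to $C^{1,\alpha}(\overline{Q_{1/2}})$ and satisfies
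	\begin{equation*}
		\|Du\|_{C^{\alpha}(\overline{Q_{1/2}})}\le C
	\end{equation*}
	and
	\begin{equation*}
		|u(x,t)-u(x,t')|\le C|t-t'|^{\frac{1+\alpha}{2-\alpha\gamma}}\quad\text{for all }(x,t),(x,t')\in Q_{1/2}.
	\end{equation*}
	Here $C$ depends only on $n$, $\lambda$, $\Lambda$, $\gamma$, $\|u\|_{L^\infty(Q_1)}$, and $\|f\|_{L^\infty(Q_1)}$.
\end{theorem}

Subtracting a linear function from $u$ and rescaling leads to the equations
\begin{equation}\label{eq:shift}
	v_t=|q+\nu Dv|^{\gamma}F(D^2v)+f,\qquad q\in\R^n,\quad \nu>0.
\end{equation}
We call $(q,\nu)$ \emph{admissible} if $|q|+\nu=1$ and either $q=0$ or $|q|\ge2\nu$. Theorem~\ref{thm:main} follows by iterating the next statement, in which $\Lip$ is the Lipschitz constant in $x$.

\begin{theorem}\label{thm:step}
	Let $\gamma>-1$ and let $F$ satisfy \ref{F1}. There are $s,\delta,\varepsilon_0\in(0,1/2)$, depending only on $n$, $\lambda$, $\Lambda$, and $\gamma$, with the following property. Let $v\in C(\overline{Q_3})$ solve \eqref{eq:shift} in $Q_3$, where $(q,\nu)$ is admissible and $\|f\|_\infty\le\varepsilon_0$. If $\Lip(v;Q_3)\le1$, then at least one of the following holds:
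	\begin{enumerate}[label=\textup{(\alph*)}]
		\item $\Lip(v;Q_s)\le1-\delta$;
		\item $\Lip(v-e\cdot x;Q_s)\le1/2$ for some unit vector $e\in\R^n$.
	\end{enumerate}
\end{theorem}

We first review earlier work. The case $\gamma=0$ belongs to the uniformly parabolic theory of L.~Wang \cite{Wan92}, and the elliptic equation $|Du|^\gamma F(D^2u)=f$ was treated by Imbert and Silvestre \cite{IS13}. For the quasilinear equation $u_t=|Du|^\gamma\Delta_p^Nu$, the gradient estimate is due to Jin and Silvestre \cite{JS17} and to Imbert, Jin, and Silvestre \cite{IJS19}; source terms were added in \cite{Att20,AR20}. The proof in \cite{LLY24} adapts the scheme of \cite{IJS19}. It constructs smooth solutions of regularized Dirichlet problems, differentiates the equation, and applies the weak Harnack inequality and the small perturbation theorem of \cite{Wan13}. The source term is handled by a separate reduction.

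Two later results weaken the hypotheses on $F$ in parts of the range. For $\gamma>0$, $f=0$, and convex or concave $F$, Lee, Lian, Yun, and Zhang \cite{LLYZ25} bound $u_t$ and deduce the optimal exponent from the elliptic theory; they also use the regularized problems of \cite{LLY24}. J.~Wang \cite{Wan26} allows nonconvex $F$ when $|\gamma|+\Lambda/\lambda-1$ is small, and obtains exponents close to $1$. Theorem~\ref{thm:main} has none of these restrictions, but our method gives only a small exponent.

We now explain the idea in the simplest case. Let $u$ be a smooth solution of $u_t=F(D^2u)$ with $|Du|\le1$. Fix a unit vector $e$ and put
\begin{equation*}
	W(z,r,t)\coloneqq\tfrac12\big(u(z+re,t)-u(z-re,t)\big).
\end{equation*}
As a difference of two solutions, $W$ solves a linear uniformly parabolic equation in $(z,t)$. It also satisfies $W_{rr}=D_z^2W e\cdot e$. Hence part of the diffusion in the direction $e$ can be transferred to $r$, and $W$ solves a uniformly parabolic equation in the $n+1$ space variables $(z,r)$. The function $r-W$ is a nonnegative solution in $\{r>0\}$ that vanishes on $\{r=0\}$, and its normal derivative there is $1-Du\cdot e$. If $r-W$ is not small at $r=1$, Hopf's lemma gives $Du\cdot e\le1-\delta$. If it is small, then $u$ is squeezed between two cones that nearly touch, so $u$ is almost linear.

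For viscosity solutions of \eqref{eq:shift}, we maximize $W$ over $e$ and use one explicit barrier. This barrier yields both alternatives of Theorem~\ref{thm:step} and the initial Lipschitz estimate, and it absorbs $f$. No regularization, existence theory, Harnack inequality, or Schauder or small perturbation theory is needed.

Several ingredients come from earlier work. The doubling of variables and the way we test the matrix inequality are those of Ishii and Lions \cite{IL90}. Treating the distance between two points as a new space variable is the basis of modulus of continuity estimates, which go back to Kruzhkov; see \cite{AC09,Li16}. The alternative between a smaller gradient and an almost linear solution is taken from \cite{DF85,JS17,IJS19}. The Ishii--Lions method was applied to the deviation from a linear function in \cite{IS13,Att20,GJS25,Wan26}, and the argument with two cones is familiar from infinity harmonic functions \cite{CE01}. The step that we believe to be new is the use of Hopf's lemma in $(z,r)$ in place of the weak Harnack inequality.

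Section~\ref{sec:prelim} fixes the notation and the notion of solution. Section~\ref{sec:two} contains the Hopf-type lemma and the proof of Theorem~\ref{thm:step}. The Lipschitz estimate and Theorem~\ref{thm:main} are proved in Section~\ref{sec:iter}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
\begin{enumerate}[label=(\roman*)]
	\item Cylinders: $Q_r(x_0,t_0)\coloneqq B_r(x_0)\times(t_0-r^2,t_0]$ and $Q_r\coloneqq Q_r(0,0)$.
	\item Norms: $\|f\|_\infty$ is the supremum of $|f|$ over the domain of the equation, and
	\begin{equation*}
		\Lip(v;Q)\coloneqq\sup\left\{\frac{|v(x,t)-v(y,t)|}{|x-y|}:(x,t),(y,t)\in Q,\ x\ne y\right\}.
	\end{equation*}
	\item H\"older spaces: $C^\alpha$ refers to the distance $\max\{|x-y|,|t-t'|^{1/2}\}$. We write $u\in C^{1,\alpha}$ if $Du\in C^\alpha$ and $u$ is $\frac{1+\alpha}2$-H\"older continuous in $t$.
	\item Pucci's operators: $\mathcal S^n$ is the space of symmetric $n\times n$ matrices, with the operator norm $\|\cdot\|$. In any dimension, $\M^+_{a,b}(M)$ and $\M^-_{a,b}(M)$ are the maximum and the minimum of $\tr(PM)$ over $aI\le P\le bI$. Since $\M^+_{a,b}(M)=b\tr M^+-a\tr M^-$, we have
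	\begin{equation}\label{eq:pucci}
		\M^+_{a,b}(M)+c\|M\|\le\M^+_{a-c,b+c}(M)\quad\text{for }0<c<a.
	\end{equation}
	\item Constants: A constant is \emph{universal} if it depends only on $n$, $\lambda$, $\Lambda$, and $\gamma$.
\end{enumerate}

\subsection{Hypothesis on $F$}
Throughout the paper $\gamma>-1$, and $F:\mathcal S^n\to\R$ satisfies the following condition with fixed $0<\lambda\le\Lambda$.
\begin{enumerate}[label=\textup{(F\arabic*)}]
	\item\label{F1} $F(0)=0$ and $\M^-_{\lambda,\Lambda}(M-N)\le F(M)-F(N)\le\M^+_{\lambda,\Lambda}(M-N)$ for all $M,N\in\mathcal S^n$.
\end{enumerate}

\subsection{Viscosity solutions and scaling}
We use the definition of \cite{Dem11,LLY24}, which gives a meaning to the singular equation where the gradient vanishes.

\begin{definition}[Viscosity solutions]\label{def:visc}
	A continuous function $u$ is a \emph{subsolution} of \eqref{eq:main} if the following hold at each interior point $X_0=(x_0,t_0)$.
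	\begin{enumerate}[label=(\roman*)]
		\item If $\varphi$ is $C^2$ in $x$ and $C^1$ in $t$, $u-\varphi$ has a local maximum at $X_0$, and $D\varphi(X_0)\ne0$, then $\varphi_t\le|D\varphi|^\gamma F(D^2\varphi)+f$ at $X_0$.
		\item If $\psi$ is $C^1$ on an interval $\mathcal I$ centered at $t_0$, and $\sup_{t\in\mathcal I}(u(x,t)-\psi(t))=u(X_0)-\psi(t_0)$ for all $x$ near $x_0$, then $\psi'(t_0)\le f(X_0)$.
	\end{enumerate}
	It is a \emph{solution} if, in addition, $-u$ is a subsolution for the operator $-F(-\,\cdot)$ and the source $-f$. We say that $v$ solves \eqref{eq:shift} if $q\cdot x+\nu v$ solves \eqref{eq:main} with the operator $\nu F(\cdot/\nu)$ and the source $\nu f$.
\end{definition}

For $\gamma\ge0$, viscosity solutions in the usual sense satisfy this definition, because $u-\psi$ has a local maximum at $X_0$ in (ii).

The class of equations \eqref{eq:shift} is invariant under scaling. If $v$ solves \eqref{eq:shift}, $p\in\R^n$, and $R,\rho,m>0$, then
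\begin{equation}\label{eq:scale}
	\tilde v(x,t)\coloneqq\frac{v(x_0+Rx,\,t_0+R^2m^{-\gamma}t)-Rp\cdot x}{R\rho}
\end{equation}
solves \eqref{eq:shift} with the data
\begin{equation}\label{eq:data}
	(\tilde q,\tilde\nu)=\Big(\frac{q+\nu p}{m},\frac{\nu\rho}{m}\Big),\qquad
	\tilde F(M)=\frac R\rho F\Big(\frac\rho RM\Big),\qquad
	\|\tilde f\|_\infty\le\frac{R}{\rho m^{\gamma}}\|f\|_\infty,
\end{equation}
and $\tilde F$ satisfies \ref{F1} with the same constants.

As in \cite{IJS19,LLY24}, a power function will serve as a barrier in time. We set
\begin{equation*}
	G(x)\coloneqq1+\frac{|x|^\beta-1}{\beta},\qquad\beta\coloneqq2+\frac1{1+\gamma}.
\end{equation*}
Then $G\in C^2(\R^n)$ and $G(x)\ge|x|$, with equality when $|x|=1$. For $x\ne0$,
\begin{equation}\label{eq:G}
	|DG|=|x|^{\beta-1},\qquad\|D^2G\|\le\beta|x|^{\beta-2},\qquad|DG|^\gamma\|D^2G\|\le\beta|x|^{1+\gamma}.
\end{equation}
Condition (ii) is used only through the following known observation (cf.\ \cite{Dem11} and \cite[Section 2]{Wan26}).

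\begin{lemma}\label{lem:zero}
	Let $u$ be a subsolution of \eqref{eq:main} and let $\psi\in C^1$. If $u(x,t)-\psi(t)-G(x-x_0)$ has a local maximum at an interior point $(x_0,t_0)$, then $\psi'(t_0)\le\|f\|_\infty$.
\end{lemma}

\begin{proof}
	Add $(t-t_0)^2$ to $\psi$. Then $(x_0,t_0)$ is the only maximum point of $u-\psi-2G(x-x_0)$ in a small closed cylinder $\overline B\times\mathcal I$ centered there. Let $(x_y,t_y)$ maximize $u-\psi-2G(x-y)$ in this cylinder, so that $(x_y,t_y)\to(x_0,t_0)$ as $y\to x_0$.

	If $x_y\ne y$ along a sequence $y\to x_0$, then (i) and \eqref{eq:G} give $\psi'(t_y)\le C|x_y-y|^{1+\gamma}+\|f\|_\infty$, and we pass to the limit. Otherwise $x_y=y$ for all $y$ near $x_0$. In that case $\mu(x)\coloneqq\max_{\mathcal I}(u(x,\cdot)-\psi)$ satisfies $\mu(x)-\mu(y)\le\frac2\beta|x-y|^\beta$ for $x,y$ near $x_0$. Hence $\mu$ is constant near $x_0$, and (ii) applies.
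\end{proof}

Finally, we state the one result that we quote. Here $\overline J^{2,\pm}$ are the closed second-order semijets of \cite{CIL92}, taken in all $n+1$ variables.

\begin{theorem}[Theorem on sums, {\cite[Theorem 3.2]{CIL92}}]\label{thm:sums}
	Let $v$ be continuous in an open subset of $\R^{n+1}$. Suppose that $v(X)-v(Y)-\varphi(X,Y)$ has a local maximum at $(X_+,X_-)$, and that $\varphi$ is $C^2$ near this point. Then for each $\sigma>0$ there are $\mathbf M_\pm\in\mathcal S^{n+1}$ such that
	\begin{equation*}
		(D_X\varphi,\mathbf M_+)\in\overline J^{2,+}v(X_+),\quad
		(-D_Y\varphi,\mathbf M_-)\in\overline J^{2,-}v(X_-),\quad
		\diag(\mathbf M_+,-\mathbf M_-)\le D^2\varphi+\sigma I,
	\end{equation*}
	where the derivatives of $\varphi$ are evaluated at $(X_+,X_-)$.
\end{theorem}

\section{The improvement of Lipschitz constants}\label{sec:two}
For $v\in C(\overline{Q_2})$ we define the \emph{two-point function}
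\begin{equation*}
	w(z,r,t)\coloneqq\frac12\max_{|h|=r}\big(v(z+h,t)-v(z-h,t)\big),\qquad(z,t)\in\overline{Q_1},\quad0\le r\le1.
\end{equation*}
It is continuous and vanishes at $r=0$. For $0<s\le1/2$ we write
\begin{equation*}
	\Omega_s\coloneqq B_s\times(0,1)\times(-s^2,0),\qquad\partial_p\Omega_s\coloneqq\partial\Omega_s\cap\{t<0\}.
\end{equation*}
We will compare $w$ with small perturbations of the function $r$. Only gradients of length close to $1$ then occur, so it is enough to assume that
\begin{equation}\label{eq:N}
	0<\nu\le1\qquad\text{and}\qquad\tfrac1{12}\le|q+\nu p|\le2\quad\text{whenever }\tfrac12\le|p|\le\tfrac32.
\end{equation}

\subsection{A parabolic inequality for the two-point function}
For a function $\Phi(z,r,t)$, the symbols $D\Phi$ and $D^2\Phi$ denote derivatives in $(z,r)\in\R^{n+1}$, and $e_{n+1}$ is the unit vector in the direction of $r$.

\begin{lemma}[Two-point inequality]\label{lem:two}
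	There are universal constants $0<\lambda'\le\Lambda'$ and $C_0\ge4$ with the following property. Let $v\in C(\overline{Q_2})$ solve \eqref{eq:shift} in $Q_2$, and assume \eqref{eq:N}. Let $\Phi\in C^2(\overline{\Omega_s})$ satisfy $|D\Phi-e_{n+1}|\le1/C_0$. If $w\le\Phi$ on $\partial_p\Omega_s$ but not everywhere in $\Omega_s$, then there is a point $(z,r,t)\in\Omega_s$ at which $w>\Phi$ and
	\begin{equation}\label{eq:two}
		\Phi_t\le\M^+_{\lambda',\Lambda'}(D^2\Phi)+C_0\frac{|D_z\Phi|^2}{r}+\|f\|_\infty.
	\end{equation}
\end{lemma}

\begin{proof}
	\textbf{(Step 1: Doubling of variables.)} Choose $\varepsilon>0$ so that $w-\Phi-\varepsilon/|t|$ takes a positive value $\mu$ in $\Omega_s$. For $j\in\mathbb N$, let $(z,h,t,t')$ maximize
	\begin{equation*}
		v(z+h,t)-v(z-h,t')-2\Phi(z,|h|,t)-\frac{2\varepsilon}{|t|}-j(t-t')^2
	\end{equation*}
	over $|z|\le s$, $|h|\le1$, $-s^2\le t<0$, and $-4\le t'\le0$. Put $r\coloneqq|h|$. The maximum is at least $2\mu$, so $2\varepsilon/|t|+j(t-t')^2$ is bounded independently of $j$. Since $v$ is uniformly continuous, we can fix $j$ so large that $-4<t'<0$ and $w(z,r,t)>\Phi(z,r,t)$. Thus $(z,r,t)\in\Omega_s$. In particular, $r>0$ and the maximum is interior.

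	From now on $\Phi$ and its derivatives are evaluated at $(z,r,t)$. Set
	\begin{equation*}
		e\coloneqq h/r,\qquad p_\pm\coloneqq\Phi_re\pm D_z\Phi,\qquad a_\pm\coloneqq|q+\nu p_\pm|^\gamma.
	\end{equation*}
	We have $|p_\pm-e|\le2/C_0\le1/2$. By \eqref{eq:N}, there is $K=K(\gamma)\ge1$ such that
	\begin{equation}\label{eq:a}
		K^{-1}\le a_\pm\le K,\qquad|a_+-a_-|\le2K|D_z\Phi|.
	\end{equation}
	Apply Theorem~\ref{thm:sums} at $X_+=(z+h,t)$ and $X_-=(z-h,t')$ with $\sigma\in(0,1/2)$. Write the spatial blocks of $\mathbf M_\pm$ as $S\pm N$, where $S,N\in\mathcal S^n$. The two jets have spatial gradients $p_\pm$, and their time derivatives differ by $2\Phi_t+2\varepsilon/t^2$. Since $q+\nu p_\pm\ne0$, the inequalities of Definition~\ref{def:visc}(i) pass to these closed jets. Subtracting them gives
	\begin{equation}\label{eq:sub}
		2\Phi_t\le a_+F(S+N)-a_-F(S-N)+2\|f\|_\infty.
	\end{equation}

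	\noindent\textbf{(Step 2: Matrix estimates.)} Let $H\coloneqq D^2\Phi+\sigma I\in\mathcal S^{n+1}$, with diagonal blocks $H_{zz}$ and $H_{rr}$. We test the matrix inequality on the spatial vector $(\xi+\eta,\xi-\eta)$, which moves $z$ by $\xi$ and $h$ by $\eta$. Since $\Phi_r/r+\sigma\le2/r$, we obtain
	\begin{equation*}
		N\xi\cdot\xi+N\eta\cdot\eta+2S\xi\cdot\eta\le H\zeta\cdot\zeta+\frac2r\big(|\eta|^2-(\eta\cdot e)^2\big),\qquad\zeta\coloneqq(\xi,\eta\cdot e).
	\end{equation*}
	The choices $\eta=0$ and $(\xi,\eta)=(0,e)$ give
	\begin{equation}\label{eq:Nbound}
		N\le H_{zz},\qquad Ne\cdot e\le H_{rr}.
	\end{equation}
	Taking a unit vector $\xi$ with $|S\xi\cdot\xi|=\|S\|$, and $\eta=\pm\theta\xi$, gives
	\begin{equation}\label{eq:Sbound}
		\theta\|S\|\le\|N\|+\|H\|+\frac{\theta^2}r\quad\text{for }0\le\theta\le1.
	\end{equation}

	\noindent\textbf{(Step 3: Ellipticity in $(z,r)$.)} Let $c\coloneqq\lambda/(5K)$ and $\theta\coloneqq nK\Lambda|D_z\Phi|/c$. We take $C_0$ so large that $\theta\le1$ and $c\theta^2\le C_0|D_z\Phi|^2$. By \ref{F1}, both $F(S+N)-F(S)$ and $F(S)-F(S-N)$ are at most $\M^+_{\lambda,\Lambda}(N)$, and $|F(S)|\le n\Lambda\|S\|$. Hence \eqref{eq:sub}, \eqref{eq:a}, \eqref{eq:Sbound}, and \eqref{eq:pucci} yield
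	\begin{align*}
		\Phi_t-\|f\|_\infty&\le\frac{a_++a_-}2\M^+_{\lambda,\Lambda}(N)+\frac{a_+-a_-}2F(S)\\
		&\le\M^+_{5c,K\Lambda}(N)+c\theta\|S\|\\
		&\le\M^+_{4c,K\Lambda+c}(N)+c\|H\|+C_0\frac{|D_z\Phi|^2}r.
	\end{align*}
	Let $4cI\le P\le(K\Lambda+c)I$. Then $P'\coloneqq P-2c\,e\otimes e\ge2cI$, so \eqref{eq:Nbound} implies
	\begin{equation*}
		\tr(PN)=\tr(P'N)+2c\,Ne\cdot e\le\tr\big(\diag(P',2c)H\big)\le\M^+_{2c,K\Lambda+c}(H).
	\end{equation*}
	Maximize over $P$, use \eqref{eq:pucci} once more, and let $\sigma\to0$. This proves \eqref{eq:two} with $\lambda'=c$ and $\Lambda'=K\Lambda+2c$.
\end{proof}

\subsection{A Hopf-type lemma}
The parameter $\kappa$ below is needed only for the Lipschitz estimate in Section~\ref{sec:iter}.

\begin{lemma}[Hopf-type lemma]\label{lem:hopf}
	For each $s\in(0,1/2]$ there is $\delta=\delta(s)\in(0,1/2)$, depending only on $s$ and universal constants, with the following property. Let $v\in C(\overline{Q_2})$ solve \eqref{eq:shift} in $Q_2$, and assume \eqref{eq:N} and $\|f\|_\infty\le\delta^2$. Suppose that, for some $\kappa\ge0$,
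	\begin{equation*}
		w(z,r,t)\le\min\{4r,\,r+\delta\}+\kappa\qquad\text{and}\qquad w(z,1,t)\le1-s^2+\kappa
	\end{equation*}
	for all $(z,t)\in Q_s$ and $r\in[0,1]$. Then
	\begin{equation*}
		w(0,r,0)\le(1-\delta)r+\kappa\quad\text{for all }r\in[0,1].
	\end{equation*}
\end{lemma}

\begin{proof}
	Fix first $A\ge1$ and then $\delta>0$ such that
	\begin{equation}\label{eq:choice}
		\lambda'A>\frac{2+4n\Lambda'+32C_0}{s^2}+1,\qquad\delta\le e^{-4A},\qquad2\delta Ae^A\le\frac{s^2}{5C_0}.
	\end{equation}
	We use the barrier
	\begin{equation*}
		\Phi\coloneqq\kappa+r+2\delta\big(1-e^{-Ag}\big),\qquad g\coloneqq\frac{2(|z|^2-t)}{s^2}-r,
	\end{equation*}
	and write $E\coloneqq2\delta Ae^{-Ag}$. In $\overline{\Omega_s}$ we have $-1\le g\le4$ and $1\le|Dg|\le5/s$. Therefore
	\begin{equation*}
		\delta^2\le E\le\frac{s^2}{5C_0}\le1\qquad\text{and}\qquad|D\Phi-e_{n+1}|=E|Dg|\le\frac1{C_0}.
	\end{equation*}

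	We check that $w\le\Phi$ on $\partial_p\Omega_s$. If $r=0$, then $g\ge0$ and $\Phi\ge0=w$. If $|z|=s$ or $t=-s^2$, then $g\ge1$ and $\Phi\ge\kappa+r+\delta\ge w$. If $r=1$, then $\Phi\ge\kappa+1-2\delta e^A\ge\kappa+1-s^2\ge w$.

	Suppose that $w\le\Phi$ fails in $\Omega_s$, and consider the point given by Lemma~\ref{lem:two}. There $\Phi<w\le4r+\kappa$. Since $ye^{-y}\le1-e^{-y}$ for every real $y$, it follows that
	\begin{equation*}
		Eg\le2\delta\big(1-e^{-Ag}\big)\le3r.
	\end{equation*}
	Together with $|D_zg|^2=16|z|^2/s^4\le8(g+r)/s^2$, this controls the singular term in \eqref{eq:two}:
	\begin{equation*}
		\frac{|D_z\Phi|^2}r\le\frac{8E}{s^2}\cdot\frac{Eg+Er}r\le\frac{32E}{s^2}.
	\end{equation*}
	Moreover, $\Phi_t=-2E/s^2$, $D^2\Phi=E(D^2g-A\,Dg\otimes Dg)$, and $\|f\|_\infty\le E$. Dividing \eqref{eq:two} by $E$, we find
	\begin{equation*}
		-\frac2{s^2}\le\frac{4n\Lambda'}{s^2}-\lambda'A+\frac{32C_0}{s^2}+1,
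	\end{equation*}
	which contradicts \eqref{eq:choice}. Thus $w\le\Phi$ in $\overline{\Omega_s}$, and in particular
	\begin{equation*}
		w(0,r,0)\le\kappa+r-2\delta(e^{Ar}-1)\le\kappa+(1-\delta)r.\qedhere
	\end{equation*}
\end{proof}

Let $\delta_0\coloneqq\delta(1/2)$, a universal constant. Since $w\le\osc_{Q_2}v$, the case $s=1/2$ contains the following statement.

\begin{corollary}\label{cor:flat}
	Let $v\in C(\overline{Q_2})$ solve \eqref{eq:shift} in $Q_2$, and assume \eqref{eq:N}, $\|f\|_\infty\le\delta_0^2$, and $\osc_{Q_2}v\le\delta_0$. If $w\le4r+\kappa$ for some $\kappa\ge0$, then $w(0,r,0)\le r+\kappa$ for all $r\in[0,1]$.
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:step}}
We first extend the Lipschitz bound to pairs of points at different times. It matters that the function $G$ in the estimate touches the cone $|x|$ along the unit sphere.

\begin{lemma}[Estimate in time]\label{lem:time}
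	Let $v\in C(\overline{Q_3})$ solve \eqref{eq:shift} in $Q_3$, where $(q,\nu)$ is admissible, $\|f\|_\infty\le1$, and $\Lip(v;Q_3)\le1$. Then, with $C_1\coloneqq3n\Lambda\beta+2$,
	\begin{equation*}
		|v(x,t)-v(y,t')|\le G(x-y)+C_1|t-t'|\quad\text{for all }(x,t),(y,t')\in Q_2.
	\end{equation*}
\end{lemma}

\begin{proof}
	The function $-v$ satisfies the same hypotheses. By symmetry and continuity, it suffices to bound $v(x,t)-v(y,t')$ from above when $t'<t<0$. If this bound fails, then for some $(y,t')\in Q_2$ and $\varepsilon>0$ the function
	\begin{equation*}
		(x,t)\mapsto v(x,t)-v(y,t')-G(x-y)-C_1(t-t')-\frac{\varepsilon}{|t|}
	\end{equation*}
	has a positive maximum over $\overline{B_3}\times[t',0)$, say at $(x,t)$. We have $t>t'$, because $G(x-y)\ge|x-y|$. We also have $|x-y|\le1$; otherwise moving $x$ toward $y$ would decrease $G(x-y)$ at a rate greater than $1$, and so increase the function. Hence the maximum is interior.

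	If $q=0$ and $x=y$, then $\nu=1$ and Lemma~\ref{lem:zero} gives $C_1\le1$. In all other cases $q+\nu DG(x-y)\ne0$, and the equation gives
	\begin{equation*}
		C_1\le n\Lambda|q+\nu DG(x-y)|^\gamma\|D^2G(x-y)\|+1\le3n\Lambda\beta+1.
	\end{equation*}
	Here we used \eqref{eq:G} and, when $q\ne0$, the bounds $1/3\le|q+\nu DG(x-y)|\le1$. Both conclusions contradict the choice of $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
	An admissible pair either equals $(0,1)$ or satisfies $\nu\le1/3$ and $|q|=1-\nu$. In both cases $1/12\le|q+\nu p|\le2$ for $1/4\le|p|\le7/4$. Consequently \eqref{eq:N} holds for $(q,\nu)$, and also for $(q+\nu e,\nu/2)$ whenever $|e|=1$.

	A universal $s\in(0,1/4]$ will be fixed in Case 2. We take $\delta=\delta(s)$ from Lemma~\ref{lem:hopf} and set $\varepsilon_0\coloneqq\min\{\delta,\delta_0\}^2$.

	\smallskip
	\noindent\textbf{(Case 1: $w(z,1,t)\le1-s^2$ for all $(z,t)\in Q_{2s}$.)} Let $(x_0,t_0)\in Q_s$, so that $Q_s(x_0,t_0)\subset Q_{2s}$. Since $w\le r$, Lemma~\ref{lem:hopf} applies to $v(x_0+\cdot,t_0+\cdot)$ with $\kappa=0$. It gives $w(x_0,r,t_0)\le(1-\delta)r$ for $r\in[0,1]$, and (a) follows.

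	\smallskip
	\noindent\textbf{(Case 2: $w(z,1,t')>1-s^2$ for some $(z,t')\in Q_{2s}$.)} There is a unit vector $e$ such that
	\begin{equation}\label{eq:extremal}
		v(z+e,t')-v(z-e,t')>2-2s^2.
	\end{equation}
	Let $(x,t)\in Q_{2s}$. Taylor's formula at $\pm e$ gives $G(x-z\pm e)\le1\pm e\cdot(x-z)+Cs^2$. Applying Lemma~\ref{lem:time} with $y=z+e$ and with $y=z-e$, we obtain
	\begin{equation*}
		v(z+e,t')-1-Cs^2\le v(x,t)-e\cdot(x-z)\le v(z-e,t')+1+Cs^2.
	\end{equation*}
	By \eqref{eq:extremal}, the function $\bar v\coloneqq v-e\cdot x$ therefore satisfies
	\begin{equation*}
		\osc_{Q_{2s}}\bar v\le C_2s^2,
	\end{equation*}
	where $C_2$ is universal and independent of $s$. We now fix $s\coloneqq\min\{1/4,\delta_0/(4C_2)\}$.

	For $(x_0,t_0)\in Q_s$, consider
	\begin{equation*}
		\tilde v(x,t)\coloneqq\frac4s\,\bar v\Big(x_0+\frac s2x,\,t_0+\frac{s^2}4t\Big),\qquad(x,t)\in\overline{Q_2}.
	\end{equation*}
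	Up to a constant, this is \eqref{eq:scale} with $R=s/2$, $\rho=1/2$, $m=1$, and $p=e$. Thus $\tilde v$ solves \eqref{eq:shift} with the pair $(q+\nu e,\nu/2)$ and a source bounded by $\delta_0^2$. Also, $\Lip(\tilde v;Q_2)\le4$ and $\osc_{Q_2}\tilde v\le4C_2s\le\delta_0$. Corollary~\ref{cor:flat} with $\kappa=0$ yields
	\begin{equation*}
		|\bar v(x_0+h,t_0)-\bar v(x_0-h,t_0)|\le|h|\quad\text{for }|h|\le s/2.
	\end{equation*}
	Since $(x_0,t_0)\in Q_s$ is arbitrary, subdividing segments gives (b).
\end{proof}

\section{$C^{1,\alpha}$-regularity via iteration}\label{sec:iter}
\subsection{Lipschitz estimate}
Corollary~\ref{cor:flat} also provides the bound that starts the iteration.

\begin{lemma}[Lipschitz estimate]\label{lem:lip}
	Let $u\in C(\overline{Q_7})$ solve \eqref{eq:main} in $Q_7$, with $\osc_{Q_7}u\le\delta_0$ and $\|f\|_\infty\le\delta_0^2$. Then $\Lip(u;Q_3)\le1$.
\end{lemma}

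\begin{proof}
	Fix $\kappa>0$ and let $R_k\coloneqq7-2^{2-k}$ for $k\ge0$. We show by downward induction on $k$ that
	\begin{equation}\label{eq:down}
		|u(x,t)-u(y,t)|\le2^k|x-y|+2\kappa\quad\text{for all }(x,t),(y,t)\in Q_{R_k}.
	\end{equation}
	For all large $k$ this holds by uniform continuity.

	Assume \eqref{eq:down} for $k+1$. Put $L\coloneqq2^k$ and let $(x_0\pm h,t_0)\in Q_{R_k}$. We may suppose that $L|h|\le1$, since otherwise the required bound follows from $\osc u\le\delta_0$. Define
	\begin{equation*}
		v(x,t)\coloneqq u(x_0+L^{-1}x,\,t_0+L^{-2-\gamma}t).
	\end{equation*}
	This change of variables maps $Q_2$ into $Q_{R_{k+1}}$, because $R_{k+1}-R_k=2/L$ and $R_{k+1}^2-R_k^2\ge4/L\ge4L^{-2-\gamma}$. By \eqref{eq:data} with $\rho=m=1/R=L$ and $p=0$, the function $v$ solves \eqref{eq:shift} with the pair $(0,1)$ and a source bounded by $\delta_0^2$. Its two-point function satisfies $w\le2r+\kappa$ by the induction hypothesis. Corollary~\ref{cor:flat} gives $w(0,L|h|,0)\le L|h|+\kappa$, which implies \eqref{eq:down} for the points $(x_0\pm h,t_0)$.

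	To finish, take $k=0$ and let $\kappa\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $s$, $\delta$, and $\varepsilon_0\le\delta_0^2$ be the constants fixed in the proof of Theorem~\ref{thm:step}, and put $\tau\coloneqq2^{-|\gamma|}s/3$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	\textbf{(Step 1: Normalization.)} Let $X_0=(x_0,t_0)\in Q_{3/4}$ and $U\coloneqq(1+2\|u\|_{L^\infty(Q_1)})/\delta_0$. By \eqref{eq:data} with $\rho=m=U/R$ and $p=0$, the function
	\begin{equation*}
		\hat u(x,t)\coloneqq U^{-1}u(x_0+Rx,\,t_0+R^{2+\gamma}U^{-\gamma}t)
	\end{equation*}
	solves an equation of the form \eqref{eq:main} whose source is bounded by $R^{2+\gamma}U^{-1-\gamma}\|f\|_\infty$. Fix $R>0$, depending only on $\gamma$, $U$, $\varepsilon_0$, and $\|f\|_\infty$, so small that this bound is at most $\varepsilon_0$ and $\hat u$ is defined on $\overline{Q_7}$. Since $\osc\hat u\le\delta_0$, Lemma~\ref{lem:lip} gives $\Lip(\hat u;Q_3)\le1$.

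	\smallskip
	\noindent\textbf{(Step 2: Iteration.)} We construct $p_k\in\R^n$ and $\rho_k>0$, starting from $p_0=0$ and $\rho_0=1$. Write $m_k\coloneqq|p_k|+\rho_k$ and
	\begin{equation*}
		v_k(x,t)\coloneqq\frac{\hat u(\tau^kx,\,\tau^{2k}m_k^{-\gamma}t)-\tau^kp_k\cdot x}{\tau^k\rho_k}.
	\end{equation*}
	We require that $v_k$ be defined on $\overline{Q_3}$ and that
	\begin{equation}\label{eq:ind}
		\Big(\frac{p_k}{m_k},\frac{\rho_k}{m_k}\Big)\text{ is admissible},\qquad\frac{\tau^k}{\rho_km_k^\gamma}\le1,\qquad\Lip(v_k;Q_3)\le1.
	\end{equation}
	This holds for $k=0$. If it holds for $k$, then \eqref{eq:data} shows that Theorem~\ref{thm:step} applies to $v_k$. We choose an alternative that holds and set
	\begin{equation*}
		(p_{k+1},\rho_{k+1},\bar v_k)\coloneqq
		\begin{cases}
			\big(p_k,\ (1-\delta)\rho_k,\ v_k\big)&\text{in case (a)},\\
			\big(p_k+\rho_ke,\ \rho_k/2,\ v_k-e\cdot x\big)&\text{in case (b)}.
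		\end{cases}
	\end{equation*}
	Admissibility is clearly preserved in case (a). In case (b) it follows from $|p_{k+1}|\ge\rho_k=2\rho_{k+1}$.

	Next, $1/2\le m_{k+1}/m_k\le2$. This is immediate in case (a). In case (b), the ratio is $3/2$ if $p_k=0$, and otherwise $|m_{k+1}-m_k|\le3\rho_k/2\le m_k/2$. The second condition in \eqref{eq:ind} is therefore preserved, since $2^{1+|\gamma|}\tau\le1$. Finally,
	\begin{equation*}
		v_{k+1}(x,t)=\frac{\rho_k}{\tau\rho_{k+1}}\,\bar v_k\big(\tau x,\,\tau^2(m_{k+1}/m_k)^{-\gamma}t\big).
	\end{equation*}
	By the choice of $\tau$, this change of variables maps $Q_3$ into $Q_s$. As $\Lip(\bar v_k;Q_s)\le\rho_{k+1}/\rho_k$, the induction is complete.

	\smallskip
	\noindent\textbf{(Step 3: H\"older estimates.)} By construction,
	\begin{equation*}
		\rho_k\le(1-\delta)^k\qquad\text{and}\qquad|p_{k+1}-p_k|\le2(\rho_k-\rho_{k+1}).
	\end{equation*}
	Hence $m_k\le2$, and $p_k$ converges to a vector $p_\infty$ with $|p_\infty-p_k|\le2\rho_k$. Since $\gamma>-1$, we have $m_k^{-\gamma}\ge2^{-1-\gamma}m_k\ge2^{-1-\gamma}\rho_k$. Thus
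	\begin{equation*}
		Q_{r_k}\subset B_{\tau^k}\times(-\tau^{2k}m_k^{-\gamma},0],\qquad\text{where }r_k\coloneqq\tau^k(2^{-1-\gamma}\rho_k)^{1/2}.
	\end{equation*}
	From \eqref{eq:ind} and Lemma~\ref{lem:time}, applied to $v_k$ with $x=y=0$, we obtain
	\begin{gather*}
		\Lip(\hat u-p_\infty\cdot x;Q_{r_k})\le3\rho_k,\\
		|\hat u(0,t)-\hat u(0,0)|\le(1+C_1)\tau^k\rho_k\le Cr_k\rho_k^{1/2}\quad\text{for }-r_k^2\le t\le0.
	\end{gather*}
	Define the universal exponent $\bar\alpha\in(0,1/2)$ by $(\tau/2)^{2\bar\alpha}=1-\delta$. Since $\tau/2\le r_{k+1}/r_k\le\tau$, we have $\rho_k\le(r_k/r_0)^{2\bar\alpha}$, and every radius in $(0,r_0]$ is comparable to a larger $r_k$.

	We now undo the normalization. There are $r_*>0$ and $C$, with the dependence stated in the theorem, such that each $X_0\in Q_{3/4}$ has a vector $p(X_0)$ with $|p(X_0)|\le C$ and
	\begin{equation*}
		\Lip\big(u-p(X_0)\cdot x;Q_r(X_0)\big)\le Cr^{2\bar\alpha},\qquad|u(x_0,t_0-r^2)-u(X_0)|\le Cr^{1+\bar\alpha}
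	\end{equation*}
	for $0<r\le r_*$. The first bound shows that $Du(X_0)$ exists and equals $p(X_0)$. It then also gives $|Du(X)-Du(X_0)|\le Cr^{2\bar\alpha}$ for $X\in Q_r(X_0)\cap Q_{3/4}$. For two points at distance less than $r_*$, we take $X_0$ to be the later one. For other pairs we use the bounds on $|u|$ and $|Du|$. We conclude that
	\begin{equation*}
		\|Du\|_{C^{2\bar\alpha}(\overline{Q_{1/2}})}\le C\qquad\text{and}\qquad|u(x,t)-u(x,t')|\le C|t-t'|^{\frac{1+\bar\alpha}2}\quad\text{in }\overline{Q_{1/2}}.
	\end{equation*}
	The theorem follows with $\alpha\coloneqq\bar\alpha/(1+|\gamma|)$, because $\alpha\le\bar\alpha$ and $0<\frac{1+\alpha}{2-\alpha\gamma}\le\frac{1+\bar\alpha}2$.
\end{proof}

\end{document}
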